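\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{prethm}{Theorem}
\renewcommand{\theprethm}{\Alph{prethm}}
\newtheorem{precor}[prethm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape(\arabic{enumi})}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\II}{\mathrm{II}}
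\newcommand{\Err}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\Large\textbf{Scalar rigidity without an index condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a closed manifold of non-negative sectional curvature whose Ricci tensor is parallel and positive, for instance any symmetric space of compact type. We show that a $1$-Lipschitz map $f\colon M\to N$ with $\scal_M\geq\scal_N\circ f$ is locally the projection of a Riemannian product with Ricci-flat fiber, unless its homotopy class imposes no bound at all on the ratio of scalar curvature to energy density. There is no assumption on spin structures, Euler characteristics or dimensions. The result follows from a scalar curvature analogue of the Eells--Sampson vanishing theorem: if the scalar curvature exceeds the energy density times the Bochner constant of the target, then the map can be made arbitrarily contracting by a homotopy and an enlargement of the metric, while a positive spectral lower bound on the scalar curvature is kept.
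\end{abstract}

{\scriptsize\textbf{\textit{Keywords---}} scalar curvature $\cdot$ comparison geometry $\cdot$ Bochner technique $\cdot$ Riemannian submersion $\cdot$ prescribed mean curvature}

\section{Introduction and main results}

Llarull \cite{Lla} proved that a $1$-Lipschitz map of non-zero degree from a closed spin manifold with $\scal\geq n(n-1)$ to the unit sphere $S^n$ is an isometry. Goette and Semmelmann \cite{GS} treated targets $N$ with non-negative curvature operator, positive Ricci curvature and $\chi(N)\neq0$, and allowed fibers of non-zero $\hat A$-genus. Tony \cite{Ton} weakened the topological hypothesis to $\chi(N)\cdot\deg_{\mathrm{hi}}(f)\neq0$, where $\deg_{\mathrm{hi}}$ is the higher mapping degree of the spin map $f$. Riedler and Tony \cite{RT} showed that the maps in this theorem are locally projections of Riemannian products. They asked how much of the index-theoretic hypothesis is needed, and whether a condition on positive scalar curvature of the fibers could replace it.

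Parts of the hypothesis have since been removed for maps of non-zero degree. Cecchini, Lockman, Tony and Zeidler \cite{CLTZ} removed the Euler characteristic for spin maps to compact symmetric spaces; see also Sun and Sun \cite{SS} for Lie groups. Wang, Wang, Xie and Zhu \cite{WWXZ} removed the spin condition for $1$-Lipschitz maps to the round sphere. In all these proofs the topological hypothesis produces a harmonic spinor or a chain of hypersurfaces, and the sharp constant is read off from that object.

In this article we separate the sharp constant from the topology. We show that any obstruction, however crude, implies sharp rigidity. Throughout, $M$ and $N$ are closed and connected, $m=\dim M\geq2$, and maps are smooth. We write $|df|^2=\tr_g f^*g_N$ for the energy density.

\begin{defi}\label{def:flexible}
A map $f\colon M\to N$ is \emph{flexible} if for every $C>0$ there are a metric $g$ on $M$ and a map $f'$ homotopic to $f$ with $\scal_g>C|df'|_g^2$. Otherwise $f$ is \emph{obstructed}.
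\end{defi}

This is a property of the homotopy class of $f$, and it does not depend on the metric of $N$.

\begin{prethm}\label{thmA}
Let $(N,g_N)$ have non-negative sectional curvature and parallel Ricci tensor $\Ric_N>0$. Let $f\colon(M,g_M)\to(N,g_N)$ be an obstructed map with
\[
\scal_M\geq\scal_N\circ f\qquad\text{and}\qquad g_M\geq f^*g_N .
\]
Then there is a closed connected Ricci-flat manifold $(F,g_F)$ such that
\[
(M,g_M)\cong(N,g_N)\times(F,g_F)\quad\text{(locally isometric)},
\]
and $f$ is the projection to the first factor.

Moreover, a homotopy class of maps $M\to N$ is obstructed if and only if every metric $g$ and every map $f$ in the class with $\scal_g\geq\tr_gf^*\Ric_N$ satisfy $\Ric_g=f^*\Ric_N$ and $\nabla df=0$.
\end{prethm}

As in \cite{RT}, \emph{locally isometric} refers to the universal covers. The targets include all locally symmetric spaces of compact type and all positive Einstein manifolds with $\sec\geq0$. The last assertion uses a scale-invariant hypothesis in the style of Listing \cite{Lis}. In that form it identifies the exact condition for rigidity.

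To state the deformation result behind Theorem~\ref{thmA}, we say that $N$ satisfies the \emph{Bochner condition} $\mathrm B(m,\kappa)$, where $\kappa>0$, if
\begin{equation}\label{eq:B}
\sum_{i,j=1}^m\ip{R^N(Le_i,Le_j)Le_j}{Le_i}\leq\kappa\,|L^*g_N|^2
\quad\text{for all linear maps }L\colon\R^m\to T_yN .
\end{equation}
The left side is the target term in the Bochner formula of Eells and Sampson \cite{ES}. For a function $U$ on $M$, let $\lambda(g,U)$ be the lowest eigenvalue of $-4\Delta_g+\scal_g-U$, and put $\lambda(g)=\lambda(g,0)$.

\begin{prethm}\label{thmB}
Let $N$ satisfy $\mathrm B(m,\kappa)$, and let $f\colon(M,g)\to N$ be a map with
\[
\lambda(g,\kappa|df|^2)>\sigma>0 .
\]
Then for every $\varepsilon>0$ there are a metric $g'\geq g$ with $\lambda(g')>\sigma$ and an $\varepsilon$-Lipschitz map $f'\colon(M,g')\to N$ homotopic to $f$. In particular, every map with $\scal_g>\kappa|df|^2$ is flexible.
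\end{prethm}

\begin{rem}[The Bochner condition]\label{rem:B}
Every closed manifold satisfies $\mathrm B(m,\kappa)$ for some $\kappa$. Diagonalize $L^*g_N$, and let $p_1,\dots,p_k$ be its non-zero eigenvalues. The left side of \eqref{eq:B} is then $\sum_{i\neq j}K_{ij}p_ip_j$, where the $K_{ij}$ are the sectional curvatures of an orthonormal $k$-frame. If $\sec_N\leq0$, every $\kappa>0$ is therefore admissible. If $\sec_N\geq0$, then
\[
\sum_{i\neq j}K_{ij}p_ip_j\leq\sum_ip_i^2\sum_{j\neq i}K_{ij},
\]
so $\Ric_N\leq\kappa g_N$ implies $\mathrm B(m,\kappa)$ for all $m$.
\end{rem}

To apply Theorem~\ref{thmA} one only needs inequalities with unspecified constants. Width bounds, minimal hypersurfaces and Dirac operators each provide such inequalities.

\begin{precor}\label{corC}
A map $f\colon M\to N$ is obstructed, so that Theorem~\ref{thmA} applies to it, in each of the following cases.
\begin{enumerate}
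\item $m\geq3$, and there is a map $h\colon M\to N'$ to a closed manifold with $\sec\leq0$, possibly a point, such that $(f,h)$ cannot be deformed into the $(m-2)$-skeleton of $N\times N'$. This holds if $(f,h)$ is non-zero on $H_m$ or $H_{m-1}$ with some coefficients, for example if it has non-zero degree.
\item $m\leq7$, and a regular fiber of $f$ is not framed cobordant in $M$ to a submanifold that is empty or admits positive scalar curvature.
\item $f$ is a spin map with $\chi(N)\cdot\deg_{\mathrm{hi}}(f)\neq0$.
\end{enumerate}
\end{precor}

For $1$-Lipschitz maps and the targets of Theorem~\ref{thmA}, case~(1) removes the spin condition from \cite{CLTZ}, and case~(3) recovers \cite[Theorem~A]{RT}. Case~(2) is a fiber condition of the kind proposed in \cite{RT}, in a homotopy-invariant form. Case~(1) and the next corollary use the spectral Urysohn width theorem \cite{O2,O3}. The proofs of Theorems~\ref{thmA} and~\ref{thmB} do not use it.

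\begin{precor}\label{corD}
Let $m\geq3$, and let $N$ satisfy $\mathrm B(m,\kappa)$. Every map $f\colon M\to N$ with $\scal_M>\kappa|df|^2$ can be deformed into the $(m-2)$-skeleton of $N$. If $\sec_N\leq0$ and $M$ admits positive scalar curvature, this holds for every map $M\to N$.
\end{precor}

For fundamental groups of closed non-positively curved manifolds, the last statement gives the strong form of Gromov's macroscopic dimension conjecture, which concerns the classifying map of $M$ itself; compare \cite{BD} for spin manifolds. The form that concerns the universal cover is proved in \cite{O1}.

\begin{ex}[Targets of larger dimension]
By Remark~\ref{rem:B}, the space $\CP^n$ with holomorphic sectional curvature $4$ satisfies $\mathrm B(m,m+2)$ for every $n$. Let $k\geq2$, let $M^{2k}$ have $\scal_M\geq4k(k+1)$, and let $f\colon M\to\CP^n$ be $1$-Lipschitz with $f_*[M]\neq0$. By Corollary~\ref{corC}(1) and Proposition~\ref{prop:equality} below, $f$ is a totally geodesic isometric immersion and $\Ric_M=(2k+2)g_M$. Its tangent spaces must then be complex, so $f$ is an isometry onto a linear $\CP^k$.
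\end{ex}

\begin{rem}[Origin of the method]
The curvature identity for graphs that we use goes back to the work of Schoen and Yau on Jang's equation \cite{SY}. The idea of enlarging a metric by graphs of prescribed weighted mean curvature, with a barrier for the height, is taken from \cite{O1,O2}. A related enlargement appears in \cite{MWXYZ}. The quantity $\scal-\kappa|df|^2$ is familiar from Ricci flow coupled to harmonic map flow \cite{Mul}. Harmonic map flow was applied to scalar rigidity by Lee and Tam \cite{LT}, and to rigidity under Ricci lower bounds by Lee and Wan \cite{LW}. Our contribution is a discrete coupling of graph enlargements to a harmonic map flow which retains the sharp Bochner constant and can be continued indefinitely.
\end{rem}

Two parts of the setting of \cite{RT} are not covered by Theorem~\ref{thmA}: maps that are only area non-increasing, and targets whose Ricci tensor is not parallel.

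\begin{que}
Does the product conclusion of Theorem~\ref{thmA} hold for every target with non-negative curvature operator and positive Ricci curvature?
\end{que}

\subsection{Structure of article}
Section~\ref{sec:sketch} explains the idea of the proof. Section~\ref{sec:prelim} treats weighted scalar curvature and the enlargement of a metric by one graph. Section~\ref{sec:setup} constructs one step of the deformation, and Section~\ref{sec:pointwise} proves its curvature estimate. In Section~\ref{sec:completion} we iterate this step and deduce the results stated above.

\section{Sketch of the proof of Theorem~\ref{thmB}}\label{sec:sketch}

This section serves only as motivation. Normalize $\kappa=1$, fix a smooth measure $\mu$, and let $S(g,\mu)$ be Perelman's weighted scalar curvature. Consider the formal evolution
\[
\partial_tg=f^*g_N,\qquad\partial_tf=\tau(f),
\]
where $\tau(f)$ is the weighted tension field. Up to a divergence, $\partial_tS=-\ip{\Ric_\mu}{f^*g_N}$. This is exactly the domain term of the Bochner formula. For a constant $a>1$ we find, again up to a divergence,
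\[
\partial_t\bigl(S-a|df|^2\bigr)\geq|\nabla df|^2+(2a-1)|\tau(f)|^2+(a-1)|f^*g_N|^2 .
\]
Divergences can be absorbed by changing $\mu$. Thus the inequality $S\geq\sigma+a|df|^2$ should persist while the metric grows in the directions in which $f$ varies. No bound on the Ricci curvature of $M$ enters.

We do not solve this system. Instead we construct a discrete step whose size $t$ is independent of the geometry of $M$. Embed $N$ in $\R^\ell$ and suppose that $f$ is $1$-Lipschitz. Solving one scalar mean curvature equation for each coordinate gives a map $u\colon M\to\R^\ell$ close to $f$. We add $t\,u^*g_{\mathrm{euc}}$ to the metric and move $f$ a fraction $t$ of the way towards $u$. The new map is again $1$-Lipschitz, however large $du$ is.

The Bochner inequality survives this procedure up to errors of order $|df|^6$. To absorb them we replace $a|df|^2$ by $E(|df|^2)$, where $E'$ starts just above $1$ and grows slowly on a logarithmic scale. The growth pays for the errors, and its slowness prevents new ones.

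\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted scalar curvature}

We use $\Delta=\dv\nabla$. A \emph{weight} is a smooth positive density $\mu=\rho\vol_g$. The divergence $\dv_\mu X=\dv_gX+X(\log\rho)$ depends only on $\mu$. Put $\Delta_\mu=\dv_\mu\nabla$ and, following Perelman \cite{Per},
\[
S(g,\mu)=\scal_g-2\Delta\log\rho-|d\log\rho|^2=\scal_g-\frac{4\Delta\sqrt\rho}{\sqrt\rho},
\qquad \Ric_\mu=\Ric_g-\nabla^2\log\rho .
\]
For a constant $s>0$ we have $S(sg,\mu)=s^{-1}S(g,\mu)$. For a function $\phi>0$ we have
\begin{equation}\label{eq:weight}
S(g,\phi\mu)=S(g,\mu)-2\phi^{-1}\Delta_\mu\phi+|d\log\phi|^2 .
\end{equation}

\begin{lem}\label{lem:weights}
\leavevmode
\begin{enumerate}
\item We have $\lambda(g,U)\geq\sigma$ if and only if $S(g,\mu)\geq U+\sigma$ for some weight $\mu$.
\item For every weight $\mu$ and vector field $X$ there is a function $\phi>0$ with
\[
S(g,\phi\mu)\geq S(g,\mu)+\dv_\mu X-\tfrac12|X|^2+|d\log\phi|^2 .
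\]
\item If $\lambda(g,C|df|^2)>0$, then some metric conformal to $g$ satisfies $\scal>C|df|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pointwise inequality says that $\sqrt\rho$ is a positive supersolution of $-4\Delta+\scal-U-\sigma$, which implies the eigenvalue bound. For the converse, take $\sqrt\rho$ to be a first eigenfunction.

(2) The operator $-2\Delta_\mu-\dv_\mu X+\frac12|X|^2$ has the quadratic form $2\int|\nabla\phi+\frac12\phi X|^2\,\mu\geq0$. Insert its positive first eigenfunction into \eqref{eq:weight}.

(3) For $m\geq3$ the operator $-4\frac{m-1}{m-2}\Delta+\scal-C|df|^2$ is positive. If $\phi$ is its first eigenfunction, use $\phi^{4/(m-2)}g$. For $m=2$ the function $\scal-C|df|^2$ has positive mean. Choose $w$ such that $\scal-C|df|^2-2\Delta w$ is constant, and use $\exp(2w)g$.
\end{proof}

Let $\Sigma$ be a hypersurface in a weighted manifold, with unit normal $\nu$ and second fundamental form $A=\nabla\nu$. Its weighted mean curvature is $h=\tr A+\nu(\log\rho)$, and its induced weight is $\mu_\Sigma=\rho\vol_\Sigma$. The derivative of $h$ under the variation $\phi\nu$ is
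\[
J\phi=-\Delta_{\mu_\Sigma}\phi-\bigl(|A|^2+\Ric_\mu(\nu,\nu)\bigr)\phi .
\]
The Gauss equation and the formula $\Delta=\Delta_\Sigma+\nabla^2_{\nu,\nu}+(\tr A)\nu$ give
\[
S(g_\Sigma,\mu_\Sigma)=S(g,\mu)-2\Ric_\mu(\nu,\nu)+h^2-|A|^2 .
\]
Together with \eqref{eq:weight} this yields, for every function $\phi>0$ on $\Sigma$,
\begin{equation}\label{eq:hypersurface}
S(g_\Sigma,\phi\mu_\Sigma)=S(g,\mu)+|A|^2+h^2+2\phi^{-1}J\phi+|d\log\phi|^2 .
\end{equation}

\subsection{Enlarging a metric by a graph}

For a function $u$ on $M$ and a number $t>0$, put
\[
\hat g=g+t\,du\otimes du,\qquad W=\sqrt{1+t|du|_g^2},\qquad Z=W^{-1}\nabla^gu .
\]
The graph of $\sqrt t\,u$ in $M\times\R$ has induced metric $\hat g$ and induced weight $W\mu$. For the normal $\nu=(\sqrt t\,Z,-W^{-1})$ we have $A=\sqrt t\,W^{-1}\nabla^2u$ and $h=\sqrt t\,\dv_\mu Z$. Downward translation has normal speed $W^{-1}$ and preserves $h$ as a function on $M$. Hence
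\begin{equation}\label{eq:jacobi}
W\,J(W^{-1})=t\,Z(\dv_\mu Z).
\end{equation}
Taking $\phi=W^{-1}$ in \eqref{eq:hypersurface} gives the weighted Schoen--Yau inequality
\begin{equation}\label{eq:graph}
S(\hat g,\mu)\geq S(g,\mu)+t\Bigl(W^{-2}|\nabla^2u|_{\hat g}^2+(\dv_\mu Z)^2+2Z(\dv_\mu Z)\Bigr).
\end{equation}
Here the Hessian is formed with $g$, and its norm is taken with $\hat g$.

\begin{lem}\label{lem:graph}
Let $\psi\colon(-\delta,\delta)\to\R$ be a diffeomorphism with $\psi(0)=0$ and $\psi'\geq\delta>0$. Let $w,b\in C^\infty(M)$ and $t>0$. There is a smooth function $u=w+v$ with $|v|<\delta$ and
\begin{equation}\label{eq:pde}
\dv_\mu Z=\psi(v)+b/W .
\end{equation}
Moreover, there is a function $\phi>0$ such that
\begin{multline}\label{eq:onegraph}
S(\hat g,\phi\mu)\geq S(g,\mu)+|d\log\phi|_{\hat g}^2\\
+t\Bigl(W^{-2}|\nabla^2u|_{\hat g}^2+\psi(v)^2+2\psi'(v)W^{-1}\ip{du}{dv}_g-(2-W^{-2})b^2\Bigr).
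\end{multline}
\end{lem}

\begin{proof}
We use the continuity method with data $(sw,sb)$, $s\in[0,1]$, starting from $u=0$. The linearization is elliptic with zeroth order coefficient $-\psi'(v)<0$, so it is invertible. It remains to give a priori bounds. These may depend on all the data, and we suppress $s$.

At a maximum of $v$ we have $du=dw$ and $\nabla^2u\leq\nabla^2w$, so \eqref{eq:pde} bounds $\psi(v)$ from above. A minimum gives a lower bound. Thus $v$ stays in a compact subinterval of $(-\delta,\delta)$.

At a maximum of $W$ we have $dW=0$, and $WJ(W^{-1})\leq\max|\Ric_\mu|$. Since $tZ(u)=W-W^{-1}$ and $\sqrt t\,|Z|\leq1$, equation \eqref{eq:jacobi} gives
\[
\psi'(v)\bigl(W-1-\sqrt t\,|dw|\bigr)\leq\max|\Ric_\mu|+\sqrt t\,|db| .
\]
This bounds $W$, so the equation is uniformly elliptic. The H\"older gradient estimate \cite[Theorem~13.1]{GT} and the Schauder estimates bound all higher derivatives. This proves existence.

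Put $k=b/W$. From $Z(k)=\dv_\mu(kZ)-k\dv_\mu Z$ we get
\[
(\dv_\mu Z)^2+2Z(\dv_\mu Z)=\psi(v)^2-k^2+2\psi'(v)Z(v)+2\dv_\mu(kZ).
\]
Insert this into \eqref{eq:graph}, and apply Lemma~\ref{lem:weights}(2) to $(\hat g,\mu)$ and $X=-2tkZ$. Since $|Z|_{\hat g}=|du|_g$, we have $\frac12|X|_{\hat g}^2=2t(1-W^{-2})b^2$. This gives \eqref{eq:onegraph}.
\end{proof}

\section{Setup and one step of the deformation}\label{sec:setup}

In this section and the next, $N$ satisfies $\mathrm B(m,1)$. We prove the following statement.

\begin{prop}\label{prop:step}
For every $a>1$ there are $\delta>0$ and a smooth function $E\colon[0,\infty)\to[0,\infty)$, with $E(0)=0$ and $E'(0)<a$, that have the following property. For every $\eta>0$ there is $t\in(0,1)$, depending only on $m,N,a,\eta$, such that for every metric $g$, weight $\mu$ and $1$-Lipschitz map $f\colon(M,g)\to N$ there are a metric $\hat g\geq g$, a weight $\hat\mu$ and a map $\hat f$ homotopic to $f$ with
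\begin{align}
\hat f^*g_N&\leq(1-t/2)\,\hat g,\label{eq:stepLip}\\
S(\hat g,\hat\mu)-E(\hat e)&\geq S(g,\mu)-E(e)+t\Bigl(\frac\delta m\,\hat e^2-\eta\Bigr).\label{eq:stepS}
\end{align}
Here $e=|df|_g^2$ and $\hat e=|d\hat f|_{\hat g}^2$.
\end{prop}

\subsection{The construction}

Embed $N$ isometrically in $\R^\ell$. Let $\II$ be its second fundamental form and $\pi$ the nearest point projection. For a $g$-orthonormal frame $e_1,\dots,e_m$, write $f_i=df(e_i)$, and use the same notation for other maps. Put
\[
H=\sum_i\II(f_i,f_i),\qquad \II_f=\bigl(\II(f_i,f_j)\bigr)_{ij},\qquad q=|f^*g_N|^2 .
\]
Then $e\leq m$ and $e^2\leq mq$. By the Gauss equation, condition $\mathrm B(m,1)$ gives
\begin{equation}\label{eq:gauss}
|H|^2-|\II_f|^2\leq q .
\end{equation}

\begin{nota}[Parameters]\label{nota:parameters}
We choose, in this order,
\begin{enumerate}
\item a small number $\delta>0$;
\item a bounded smooth function $c\colon[0,\infty)\to[1,\infty)$ with
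\begin{equation}\label{eq:slow}
0\leq xc'(x)\leq\delta^2,
\end{equation}
which defines $E(x)=\int_0^xc$;
\item a large number $R\geq2$;
\item a small number $t>0$.
\end{enumerate}
The letter $C$ denotes constants that depend only on $m$ and the embedded manifold $N$. For instance $|H|+|\II_f|\leq Ce$. Constants $C_\delta$ may also depend on $\delta$, constants $C_c$ on $\delta,c$, and constants $C_R$ on $\delta,c,R$. No constant depends on $t$ or on $(M,g,\mu,f)$. Norms and Hessians without a label refer to $g$.
\end{nota}

Let $\psi(x)=\delta x(1-x^2/\delta^2)^{-2}$ for $|x|<\delta$. The function $\psi'-\delta$ is non-negative, vanishes to second order at $0$, and has poles of order three at $\pm\delta$. Hence
\begin{equation}\label{eq:psi}
0\leq\psi'-\delta\leq C_\delta|\psi|^{3/2},\qquad x\psi(x)\geq\delta x^2 .
\end{equation}

Set $(g_0,\mu_0)=(g,\mu)$. For $\alpha=1,\dots,\ell$ in turn, apply Lemma~\ref{lem:graph} to $(g_{\alpha-1},\mu_{\alpha-1})$, with the coordinate functions $w=f^\alpha$ and $b=H^\alpha$. The vector $H$ is always the one computed with $g$. We obtain $u^\alpha=f^\alpha+v^\alpha$, together with $W_\alpha$, $Z_\alpha$ and $\phi_\alpha$, and we set
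\[
g_\alpha=g_{\alpha-1}+t\,du^\alpha\otimes du^\alpha,\qquad\mu_\alpha=\phi_\alpha\mu_{\alpha-1}.
\]
Regard $u$, $v$ and $\Psi=(\psi(v^\alpha))_\alpha$ as maps to $\R^\ell$. Note that $|v|\leq C\delta$. Define
\[
\hat g=g_\ell=g+t\,u^*g_{\mathrm{euc}},\qquad\hat f=\pi(f+tv).
\]
For small $t$, the maps $\pi(f+sv)$ with $0\leq s\leq t$ form a homotopy from $f$ to $\hat f$. Errors will be controlled by the non-negative functions
\[
G=|\Psi|^2+\sum_\alpha\Bigl(W_\alpha^{-2}\bigl|\nabla^2_{g_{\alpha-1}}u^\alpha\bigr|_{g_\alpha}^2+t^{-1}|d\log\phi_\alpha|_{g_\alpha}^2\Bigr),
\qquad
D=\sum_\alpha W_\alpha^{-1}|du^\alpha|_{g_{\alpha-1}}^2 .
\]

\subsection{Estimates that hold everywhere}

\begin{lem}\label{lem:global}
If $\delta$ and $t$ are small, then \eqref{eq:stepLip} holds, and
\begin{equation}\label{eq:D}
\hat e\leq e+Ct(1+\sqrt D),\qquad|du|^2\leq D\exp(2tD).
\end{equation}
Moreover $S(\hat g,\mu_\ell)\geq S(g,\mu)+t\Gamma$, where, for a suitable constant $C_\delta$,
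\begin{equation}\label{eq:Gamma}
\Gamma=(1-\delta)G+2\delta\sum_\alpha W_\alpha^{-1}\ip{du^\alpha}{dv^\alpha}_{g_{\alpha-1}}-\sum_\alpha(2-W_\alpha^{-2})(H^\alpha)^2-C_\delta e^3 .
\end{equation}
\end{lem}

\begin{proof}
We have $d\hat f=d\pi\circ\bigl((1-t)df+t\,du\bigr)$, and $d\pi$ has operator norm at most $1+C\delta t$ at $f+tv$. For a tangent vector $\xi$, the Cauchy--Schwarz inequality gives
\[
\bigl((1-t)|\xi|+t|du(\xi)|\bigr)^2\leq\bigl((1-t)^2+t\bigr)\bigl(|\xi|^2+t|du(\xi)|^2\bigr)=(1-t+t^2)|\xi|_{\hat g}^2 .
\]
This proves \eqref{eq:stepLip}, and in particular $\hat e\leq m$.

Next, $|du^\alpha|_{\hat g}\leq|du^\alpha|_{g_\alpha}=W_\alpha^{-1}|du^\alpha|_{g_{\alpha-1}}$, so $|du|_{\hat g}^2\leq D$. Thus $\sqrt{\hat e}\leq(1+Ct)(\sqrt e+t\sqrt D)$. As $e,\hat e\leq m$, the first inequality of \eqref{eq:D} follows.

For the second, $tD=\sum(W_\alpha-W_\alpha^{-1})\geq\sum\log W_\alpha$ and $g_\alpha\leq W_\alpha^2g_{\alpha-1}$. Therefore
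\[
|du^\alpha|^2\leq|du^\alpha|_{g_{\alpha-1}}^2\prod_{\beta<\alpha}W_\beta^2\leq\exp(2tD)\,W_\alpha^{-1}|du^\alpha|_{g_{\alpha-1}}^2 .
\]

Finally, $\ip{du^\alpha}{dv^\alpha}_{g_{\alpha-1}}\geq-\frac14|df^\alpha|_{g_{\alpha-1}}^2\geq-\frac14e$. By \eqref{eq:psi} and Young's inequality,
\[
2\bigl(\psi'(v^\alpha)-\delta\bigr)W_\alpha^{-1}\ip{du^\alpha}{dv^\alpha}_{g_{\alpha-1}}\geq-C_\delta|\psi(v^\alpha)|^{3/2}e\geq-\delta\psi(v^\alpha)^2-C_\delta e^4 .
\]
Sum \eqref{eq:onegraph} over $\alpha$ and use $e^4\leq me^3$.
\end{proof}

\subsection{Linearization where the gradient is bounded}

Let $\Omega=\{|du|\leq2R\}$. We write $\Err$ for any function on $\Omega$ whose absolute value is at most $C_R\sqrt t\,(1+G)$. For a map $\Phi\colon M\to\R^\ell$, put
\[
X_\Phi=\sum_\alpha\Phi^\alpha Z_\alpha .
\]
We only take divergences of vector fields of this form. Equation \eqref{eq:pde} computes them without any bound on the derivative of the original weight.

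\begin{lem}\label{lem:linear}
For small $t$ the following hold on $\Omega$.
\begin{enumerate}
\item $|\nabla^2u|^2+|\Psi|^2\leq G+\Err$, and
\[
\Gamma\geq\delta G+(1-2\delta)\bigl(|\nabla^2u|^2+|\Psi|^2\bigr)+2\delta\ip{du}{dv}-|H|^2-C_\delta e^3+\Err .
\]
\item $|\hat e-e|\leq C_Rt$, and
\[
\frac{E(e)-E(\hat e)}t=c(e)\Bigl(|du\circ df^*|^2-2\ip{df}{dv}-2\ip Hv\Bigr)+\Err .
\]
\item If $|\Phi|\leq C_R$ and $|d\Phi|\leq C_R(1+|\nabla^2u|)$, then
\[
\dv_{\mu_\ell}X_\Phi=\ip\Phi{\Psi+H}+\ip{d\Phi}{du}+\Err .
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $\Omega$ the quantities $g_\alpha-g$, $W_\alpha-1$ and $Z_\alpha-\nabla u^\alpha$ are bounded by $C_Rt$. Since $g_\alpha-g=t\sum_{\beta\leq\alpha}du^\beta\otimes du^\beta$, the Levi-Civita connections of $g_\alpha$ and $g$ differ by at most $C_Rt|\nabla^2u|$. So the sum of the Hessian terms in $G$ differs from $|\nabla^2u|^2$ by at most $C_Rt|\nabla^2u|^2$. With \eqref{eq:Gamma} this gives (1).

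In an orthonormal frame, $\hat e$ is a fixed smooth function of $t$ and of $(f,v,df,du)$, and the latter variables range over a compact set. We expand it at $t=0$. The change of metric contributes $-\ip{u^*g_{\mathrm{euc}}}{f^*g_N}=-|du\circ df^*|^2$ to the first derivative. The change of map contributes
\[
2\ip{df}{d(v^\top)}=2\ip{df}{dv}+2\ip Hv,
\]
where $\top$ denotes the projection to $T_fN$. Taylor's theorem gives (2).

By \eqref{eq:pde},
\[
\dv_{\mu_\ell}Z_\alpha=\psi(v^\alpha)+H^\alpha/W_\alpha+\sum_{\beta\geq\alpha}Z_\alpha(\log\phi_\beta).
\]
The last sum is bounded by $C_R\sqrt{tG}$. This gives (3).
\end{proof}

\section{Pointwise computations}\label{sec:pointwise}

We add two divergences to $\Gamma$. The first recovers the second fundamental form of $N$ from $|\nabla^2u|^2$. The second expresses that the motion of $f$ dissipates energy. In this section $\dv$ means $\dv_{\mu_\ell}$. Fix a smooth function $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$.

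\subsection{The curvature of the target}

For $y\in N$, define a trilinear form on $\R^\ell$ by $\Theta_y(\xi_1,\xi_2,\xi_3)=\ip{\II_y(\xi_1^\top,\xi_2^\top)}{\xi_3}$. For $r\in(0,1)$ put $\zeta_1=\zeta(|du|/r)$. Define $\Phi_1\colon M\to\R^\ell$ and the vector field $X_1$ by
\[
\ip{\Phi_1}\xi=\zeta_1\sum_j\Theta_f(\xi,u_j,u_j),\qquad X_1=X_{\Phi_1}.
\]

\begin{lem}\label{lem:gauss}
There is $r$, depending only on $m,N,\delta$, such that on $\Omega$
\[
|\nabla^2u|^2-2\dv X_1\geq|H|^2-q-\delta\bigl(|\nabla^2u|^2+|\Psi|^2+|dv|^2+q\bigr)-C_\delta e^3+\Err .
\]
\end{lem}

\begin{proof}
Put $\II_u=(\II(u_i^\top,u_j^\top))_{ij}$, and write $u_{ij}$ for the components of $\nabla^2u$. Then
\begin{align*}
\ip{d\Phi_1}{du}={}&\zeta_1\sum_{i,j}\Bigl(\Theta(u_i,u_j,u_{ij})+\Theta(u_i,u_{ij},u_j)+(\partial_{f_i}\Theta)(u_i,u_j,u_j)\Bigr)\\
&+\sum_{i,j}e_i(\zeta_1)\,\Theta(u_i,u_j,u_j).
\end{align*}
All terms vanish unless $|du|\leq r$. The first equals $\zeta_1\ip{\II_u}{\nabla^2u}$. The normal parts of $u_j$ and $v_j$ agree, and $|d\zeta_1|\leq C|\nabla^2u|/r$. So the second and fourth terms are bounded by $Cr|dv||\nabla^2u|$, and $|\Phi_1|\leq Cr|dv|$.

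The form $\Theta$ vanishes whenever its last argument is tangent to $N$. Differentiating this fact gives, for tangent vectors $\xi_0,\dots,\xi_3$,
\[
(\partial_{\xi_0}\Theta)(\xi_1,\xi_2,\xi_3)=-\ip{\II(\xi_1,\xi_2)}{\II(\xi_0,\xi_3)} .
\]
Both $f_i$ and $u_i$ differ from $u_i^\top$ by at most $|dv|$. Hence the third term differs from $-\zeta_1|\II_u|^2$ by at most $C|du|^3|dv|$. Where $|du|\leq r$ we have $|dv|\leq C$, and so $|du|^2\leq2e+C|dv|$. Lemma~\ref{lem:linear}(3) now gives
\[
\Bigl|\dv X_1-\zeta_1\bigl(\ip{\II_u}{\nabla^2u}-|\II_u|^2\bigr)\Bigr|\leq CrQ+\Err,
\qquad Q\coloneqq|\nabla^2u|^2+|\Psi|^2+|dv|^2+q .
\]
Since $|\nabla^2u|^2\geq\zeta_1\bigl(2\ip{\II_u}{\nabla^2u}-|\II_u|^2\bigr)$, we obtain
\begin{equation}\label{eq:X1}
|\nabla^2u|^2-2\dv X_1\geq\zeta_1|\II_u|^2-CrQ+\Err .
\end{equation}

We claim that
\begin{equation}\label{eq:compareII}
\zeta_1|\II_u|^2\geq|\II_f|^2-CrQ-Cr^{-2}e^3 .
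\end{equation}
If $|df|>r/4$, this follows from $|\II_f|^2\leq Ce^2\leq Cr^{-2}e^3$. Suppose $|df|\leq r/4$. If $|dv|\leq|df|$, then $\zeta_1=1$ and $|\II_u|^2\geq|\II_f|^2-C|df|^3|dv|$. If $|dv|>|df|$, then $|\II_f|^2\leq C|df|^3|dv|$. In both cases \eqref{eq:compareII} follows from $|df|^3|dv|\leq r(e^2+|dv|^2)$.

Combine \eqref{eq:X1}, \eqref{eq:compareII} and \eqref{eq:gauss}, and choose $r$ with $Cr\leq\delta$.
\end{proof}

\subsection{The change of the energy}

Write $c_f=c(|df|^2)$ and $c_u=c(|du|^2)$, and put
\[
\Phi_2=\zeta\Bigl(\frac{|du|}{2R}\Bigr)(c_u-\delta)\,v,\qquad X_2=X_{\Phi_2}.
\]

\begin{lem}\label{lem:energy}
If $\delta$ is small in terms of $m$ and $N$, then on $\{|du|\leq R\}$
\[
\frac{E(e)-E(\hat e)}t+2\delta\ip{du}{dv}+2\dv X_2\geq\frac{c(e)}{1+e}\,q+\delta|dv|^2-\delta|\nabla^2u|^2-C\delta q+\Err .
\]
\end{lem}

\begin{proof}
By \eqref{eq:slow} we have $|dc_u||du|\leq2\delta^2|\nabla^2u|$. By Lemma~\ref{lem:linear}, the left side is therefore at least
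\begin{equation}\label{eq:energyterms}
\begin{split}
&c_f|du\circ df^*|^2+2c_f|dv|^2+2(c_u-c_f)\ip{du}{dv}+2(c_u-c_f)\ip Hv\\
&\qquad+2(c_u-\delta)\ip v\Psi-2\delta\ip Hv-4\delta^2|v||\nabla^2u|+\Err .
\end{split}
\end{equation}
Condition \eqref{eq:slow} also gives $|c_u-c_f|\leq2\delta^2\bigl|\log(|du|/|df|)\bigr|$ when $du$ and $df$ are non-zero. The two estimates that we derive from this are immediate if one of them vanishes.

If $|du|\geq|df|$, then $c_u-c_f$ and $\ip{du}{dv}$ are both non-negative. If $|du|<|df|$, then $(c_f-c_u)|du|\leq2\delta^2(|df|-|du|)\leq2\delta^2|dv|$. In either case
\[
2(c_u-c_f)\ip{du}{dv}\geq-4\delta^2|dv|^2 .
\]

If $|du|\geq\frac12|df|$, then $|c_u-c_f||df|\leq4\delta^2|dv|$, and we use $|H|\leq C|df|$. If $|du|<\frac12|df|$, then $|c_u-c_f|\leq c_f$ and $|H|\leq C|dv|^2$, and we use $|v|\leq C\delta$. In either case
\[
2|c_u-c_f||H||v|\leq C\delta c_f|dv|^2+C\delta^2|v|^2 .
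\]

For $\delta\leq\frac14$, the remaining terms satisfy
\begin{gather*}
2(c_u-\delta)\ip v\Psi\geq\tfrac32\delta|v|^2,\qquad2\delta|H||v|\leq\delta|v|^2+C\delta q,\\
4\delta^2|v||\nabla^2u|\leq\delta|\nabla^2u|^2+4\delta^3|v|^2 .
\end{gather*}
Insert these estimates into \eqref{eq:energyterms}. For small $\delta$ the total coefficient of $|v|^2$ is non-negative, and that of $|dv|^2$ is at least $c_f+\delta$. Finally,
\[
q=|df\circ df^*|^2\leq\bigl(|du\circ df^*|+\sqrt e\,|dv|\bigr)^2\leq(1+e)\bigl(|du\circ df^*|^2+|dv|^2\bigr).\qedhere
\]
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put
\[
X=2X_2-2(1-4\delta)X_1,\qquad\Xi=\Gamma+\frac{E(e)-E(\hat e)}t+\dv X .
\]
The field $X$ is smooth and supported in $\Omega$, and $|X|_{\hat g}\leq C_R$. Apply Lemma~\ref{lem:weights}(2) to $(\hat g,\mu_\ell)$ and $tX$. By Lemma~\ref{lem:global} we obtain a weight $\hat\mu$ with
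\[
S(\hat g,\hat\mu)-E(\hat e)\geq S(g,\mu)-E(e)+t\,\Xi-C_Rt^2 .
\]
It therefore suffices to choose the parameters so that, for all small $t$,
\begin{equation}\label{eq:goal}
\Xi\geq\frac\delta m\,\hat e^2-\frac\eta2\qquad\text{on }M .
\end{equation}

\emph{The set $\{|du|\leq R\}$.} Add the estimate for $\Gamma$ in Lemma~\ref{lem:linear}(1), the inequality of Lemma~\ref{lem:energy}, and $1-4\delta$ times the inequality of Lemma~\ref{lem:gauss}. The terms $2\delta\ip{du}{dv}$ cancel. The resulting coefficients of $|\nabla^2u|^2$, $|\Psi|^2$ and $|dv|^2$ are non-negative. Using $|H|^2\leq Cq$ and $e^3\leq meq$, we find
\begin{equation}\label{eq:main}
\Xi\geq\delta G+\Bigl(\frac{c(e)}{1+e}-1-C_0\delta-C_1e\Bigr)q+\Err .
\end{equation}
Here $C_0>0$ depends only on $m,N$, and $C_1>0$ depends only on $m,N,\delta$. Neither depends on $c$.

Fix $\delta$ so small that the preceding lemmas hold and $1+(C_0+2)\delta<a$. For $b\in(0,1)$ consider
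\[
c(x)=1+(C_0+2)\delta+\delta^2\log\frac{1+x/b}{1+x}.
\]
This function is bounded and satisfies \eqref{eq:slow}, and $E'(0)=c(0)<a$. We choose $b$ so that
\begin{equation}\label{eq:choicec}
c(x)\geq(1+x)\bigl(1+(C_0+1)\delta+C_1x\bigr)\qquad\text{for }0\leq x\leq m .
\end{equation}
This is possible for the following reason. On some interval $[0,x_0]$ with $x_0>0$ independent of $b$, the right side is at most $c(0)$. On $[x_0,m]$, the left side tends to infinity uniformly as $b\to0$.

Now \eqref{eq:main} gives $\Xi\geq\delta G+\frac\delta me^2+\Err$. Since $|\hat e-e|\leq C_Rt$, inequality \eqref{eq:goal} holds on $\{|du|\leq R\}$ for any fixed $R$, once $t$ is small.

\emph{The set $\{|du|\geq R\}$.} In any metric we have $2\ip{du^\alpha}{dv^\alpha}\geq|du^\alpha|^2-|df^\alpha|^2$. Hence \eqref{eq:Gamma} and \eqref{eq:D} give
\[
\Gamma+\frac{E(e)-E(\hat e)}t\geq(1-\delta)G+\delta D-C_c(1+\sqrt D).
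\]
The field $X_1$ vanishes near this set, and $X_2$ vanishes outside $\Omega$. On $\Omega$ we have $\ip v\Psi\geq0$ and $\ip{du}{dv}\geq-m/4$. Moreover, the gradient of the scalar factor in $\Phi_2$ is bounded by $C_c|\nabla^2u|/|du|$. So Lemma~\ref{lem:linear} gives
\[
\dv X\geq-C_c(1+|\nabla^2u|)+\Err\geq-\tfrac14G-C_c+\Err .
\]
For small $t$ we have $|\Err|\leq\frac14(1+G)$. We conclude that $\Xi\geq\frac\delta2D-C_c$ on all of $\{|du|\geq R\}$.

If $tR^2\leq1$, the second inequality of \eqref{eq:D} forces $D\geq R^2/3$ on this set. As $C_c$ is independent of $R$, we can fix $R$ with $\delta R^2/6-C_c\geq m$. Since $\hat e\leq m$, inequality \eqref{eq:goal} follows.
\end{proof}

\section{Completing the proofs and their applications}\label{sec:completion}

\subsection{The deformation and rigidity theorems}

\begin{proof}[Proof of Theorem~\ref{thmB}]
After replacing $g_N$ by $\kappa g_N$ we may assume $\kappa=1$. Choose $a>1$ and $\sigma_0>\sigma$ with $\lambda(g,a|df|^2)\geq\sigma_0$. Let $\delta$ and $E$ be given by Proposition~\ref{prop:step}.

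The assertion is unchanged if we multiply $g$ by a constant and divide $\sigma,\sigma_0$ by that constant. Since $E'(0)<a$, we may thus assume that $f$ is $1$-Lipschitz and $E(|df|^2)\leq a|df|^2$. By Lemma~\ref{lem:weights}(1), there is a weight $\mu$ with $S(g,\mu)\geq\sigma_0+E(|df|^2)$.

Let $L\geq1$ be a Lipschitz constant for $E'$ on $[0,2m]$. For $x\in[0,m]$ and $s\in[0,1]$,
\begin{equation}\label{eq:rescale}
E\bigl((1+s)x\bigr)-(1+s)E(x)=(1+s)\int_0^x\bigl(E'((1+s)y)-E'(y)\bigr)\,dy\leq Lsx^2 .
\end{equation}
Put $\gamma=\min\{\frac12,\frac\delta{mL}\}$ and $\eta=\gamma(\sigma_0-\sigma)/4$. Let $t$ be given by Proposition~\ref{prop:step}, and put $s=\gamma t$.

Starting from $(g,\mu,f)$, we construct triples $(g^{(k)},\mu^{(k)},f^{(k)})$ such that $f^{(k)}$ is $1$-Lipschitz for $g^{(k)}$ and
\[
S(g^{(k)},\mu^{(k)})\geq\sigma_k+E\bigl(|df^{(k)}|^2\bigr),\qquad\sigma_{k+1}=(1+s)(\sigma_k-\eta t).
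\]
Apply Proposition~\ref{prop:step} to the $k$-th triple, and take $\bigl((1+s)^{-1}\hat g,\hat\mu,\hat f\bigr)$ as the next one. The new map is $1$-Lipschitz because $(1+s)(1-t/2)\leq1$. Its energy density is $(1+s)\hat e$. By \eqref{eq:stepS} and \eqref{eq:rescale}, the new weighted scalar curvature is at least
\[
\sigma_{k+1}+(1+s)E(\hat e)+\frac{t\delta}m\,\hat e^2\geq\sigma_{k+1}+E\bigl((1+s)\hat e\bigr).
\]
This completes the induction. The same $t$ is used in every step.

Put $g'=(1+s)^kg^{(k)}$ and $f'=f^{(k)}$. Then $g'\geq g$, and $f'$ is homotopic to $f$ and $(1+s)^{-k/2}$-Lipschitz. Furthermore,
\[
\lambda(g')\geq(1+s)^{-k}\sigma_k\geq\sigma_0-\eta t\sum_{j\geq0}(1+s)^{-j}\geq\sigma_0-\frac{2\eta}\gamma>\sigma .
\]
Taking $k$ large proves the first assertion.

If $Cm\varepsilon^2<\sigma$, then $\lambda(g',C|df'|^2)>0$. By Lemma~\ref{lem:weights}(3), the map $f$ is therefore flexible whenever $\lambda(g,\kappa|df|^2)>0$.
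\end{proof}

The equality case follows by the perturbation argument of Bourguignon and Kazdan--Warner \cite{KW}, applied to the metric and the map together.

\begin{prop}\label{prop:equality}
Let $N$ satisfy $\mathrm B(m,\kappa)$, and let $f\colon(M,g)\to N$ be obstructed with $\scal_g\geq\kappa|df|^2$. Then $\Ric_g=\kappa f^*g_N$ and $\nabla df=0$.
\end{prop}

\begin{proof}
By the preceding proof, $\lambda(g',\kappa|df'|_{g'}^2)\leq0$ for all metrics $g'$ and all maps $f'$ homotopic to $f$. Hence $\scal_g=\kappa|df|^2$, and $(g,f)$ maximizes this eigenvalue. The eigenvalue is simple, and at $(g,f)$ its eigenfunction is constant. Its first variation in the direction of a symmetric tensor $\dot g$ and a vector field $\dot f$ along $f$ gives
\[
0=\int_M\Bigl(-\ip{\Ric_g-\kappa f^*g_N}{\dot g}+2\kappa\ip{\tau(f)}{\dot f}\Bigr)\vol_g ,
\]
where $\tau(f)=\tr\nabla df$. Thus $\Ric_g=\kappa f^*g_N$, and $f$ is harmonic. The Bochner formula \cite{ES} and \eqref{eq:B} yield
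\[
\int_M|\nabla df|^2=\int_M\Bigl(\sum_{i,j}\ip{R^N(f_i,f_j)f_j}{f_i}-\ip{\Ric_g}{f^*g_N}\Bigr)\leq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The manifold $N$ is locally a product of Einstein manifolds, and the metric $\bar g=\Ric_N$ rescales each factor by a constant. So $\bar g$ has the same Levi-Civita connection as $g_N$, has $\sec\geq0$, and satisfies $\Ric_{\bar g}=\bar g$. By Remark~\ref{rem:B}, it satisfies $\mathrm B(m,1)$.

Proposition~\ref{prop:equality} for the target $(N,\bar g)$ proves the ``only if'' part of the last assertion. Conversely, a flexible class contains a pair with $\scal_g>\tr_gf^*\Ric_N$, and then $\Ric_g\neq f^*\Ric_N$.

Now let $f$ be as in the first assertion. Since $df\circ df^*\leq1$ and $\Ric_N>0$,
\[
\scal_M\geq\scal_N\circ f\geq\tr(\Ric_N\circ df\circ df^*)=\tr_{g_M}f^*\Ric_N .
\]
Therefore $\Ric_M=f^*\Ric_N$ and $\nabla df=0$. Both inequalities are then equalities, which forces $df\circ df^*=1$. So $f$ is a Riemannian submersion whose vertical and horizontal distributions are parallel. By de Rham's theorem, the induced map of universal covers is the projection of a Riemannian product. Let $F$ be a component of a fiber. It is Ricci-flat because $f^*\Ric_N$ vanishes on vertical vectors.
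\end{proof}

\subsection{Criteria for a map to be obstructed}

We use the following result.

\begin{thm}[\cite{O2} for $m\geq4$, \cite{O3} for $m=3$]\label{thm:width}
For each $m\geq3$ there is a constant $C_m$ with the following property. Every closed connected Riemannian $m$-manifold with $\lambda(g)\geq1$ has a continuous map to a simplicial complex of dimension at most $m-2$ whose fibers have diameter at most $C_m$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{corD}]
Fix a triangulation of $N$. By Theorem~\ref{thmB} and rescaling, we may assume that $\lambda(g)\geq1$ and that $f$ has arbitrarily small Lipschitz constant. Pull back the open stars of a fine subdivision of the complex in Theorem~\ref{thm:width}. This gives a finite open cover $(U_i)$ of $M$, of multiplicity at most $m-1$, by sets of diameter at most $C_m+1$.

We may assume that each $f(U_i)$ lies in the open star of a vertex $y_i$ of $N$. Let $(\varphi_i)$ be a partition of unity subordinate to the cover. The point $\sum_i\varphi_i(x)y_i$ lies in the smallest simplex containing $f(x)$. So this formula defines a map homotopic to $f$, with image in the $(m-2)$-skeleton.

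If $\sec_N\leq0$ and $\scal_M>0$, the hypothesis holds for all small $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Suppose that $f$ is flexible, and choose $\kappa$ such that $N$ satisfies $\mathrm B(m,\kappa)$. After a homotopy and a change of metric, we have $\scal_g>\kappa|df|^2$.

(1) The product $N\times N'$ satisfies $\mathrm B(m,\kappa)$ for every constant rescaling of $N'$. Indeed, the second factor contributes non-positively to the left side of \eqref{eq:B}, and it can only increase the right side. If $N'$ is scaled small enough, then $\scal_g>\kappa|d(f,h)|^2$. This contradicts Corollary~\ref{corD}.

(2) Let $n=\dim N$. Compose $f$ with a map $N\to S^n$ that collapses the complement of a small ball around a regular value. This does not change the framed fiber over that value. By Theorem~\ref{thmB}, the composition is homotopic to an arbitrarily contracting map, for a metric and a weight with $S\geq1$. We now apply the usual descent by $\mu$-bubbles \cite{Gro}.

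Let $Y$ be a closed weighted manifold of dimension at most $7$ with $S\geq\sigma$. Let $w=(w_0,\dots,w_k)\colon Y\to S^k$ be $\varepsilon$-Lipschitz, where $k\geq1$. After a small perturbation, $\pm\frac12$ are regular values of $w_0$. On $\{|w_0|<\frac12\}$ put $h=-2\pi\varepsilon\tan(\pi w_0)$, so that $h^2-2|dh|\geq-4\pi^2\varepsilon^2$.

By the existence theorem for weighted $\mu$-bubbles \cite[Section~3]{CL}, there is a smooth closed hypersurface $\Sigma\subset\{|w_0|<\frac12\}$ that bounds a region containing $\{w_0\leq-\frac12\}$ and disjoint from $\{w_0\geq\frac12\}$. It has weighted mean curvature $h$, and the operator $J-\nu(h)$ is non-negative on it. Insert a first eigenfunction of this operator on each component into \eqref{eq:hypersurface}. We obtain a weight on $\Sigma$ with $S\geq\sigma-4\pi^2\varepsilon^2$.

The normalization of $(w_1,\dots,w_k)$ is a $2\varepsilon$-Lipschitz map $\Sigma\to S^{k-1}$. Its regular fibers are framed cobordant in $Y$ to those of $w$. To see this, replace $w_0$ by a defining function of $\Sigma$ that is negative on the region; the linear homotopy between the two maps avoids $0\in\R^{k+1}$.

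After $n$ steps we obtain a submanifold that is framed cobordant to the fiber of $f$ and carries a weight with $S>0$. In dimensions $0$ and $1$ it must be empty. In higher dimensions it admits positive scalar curvature by Lemma~\ref{lem:weights}. This contradicts the hypothesis.

(3) The Dirac operator $\mathcal D$ associated with a spin map and twisted by the Mishchenko--Fomenko bundle has index $\chi(N)\cdot\deg_{\mathrm{hi}}(f)$ \cite[Theorem~5.4]{Ton}. This index is unchanged under homotopies of $f$ and changes of metric. The Schr\"odinger--Lichnerowicz formula gives $\mathcal D^2\geq\frac14\scal_g-C|df|^2$, where $C$ depends only on $m$ and $N$. Since $f$ is flexible, $\mathcal D$ is invertible for a suitable metric and map. So the index vanishes, a contradiction.
\end{proof}

\begin{thebibliography}{MWXYZ}
\small

\bibitem[BD]{BD} D.~Bolotov and A.~Dranishnikov, \emph{On Gromov's scalar curvature conjecture}, Proc. Amer. Math. Soc. 138 (2010), 1517--1524.

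\bibitem[CLTZ]{CLTZ} S.~Cecchini, S.~Lockman, T.~Tony and R.~Zeidler, \emph{Scalar curvature rigidity for compact symmetric spaces}, arXiv:2612.31341.

\bibitem[CL]{CL} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024), 707--740.

\bibitem[ES]{ES} J.~Eells and J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem[GT]{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[GS]{GS} S.~Goette and U.~Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002), 65--78.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in scalar curvature, Vol.~1, World Scientific, 2023.

\bibitem[KW]{KW} J.~L.~Kazdan and F.~W.~Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27, Part~2 (1975), 309--319.

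\bibitem[LT]{LT} M.-C.~Lee and L.-F.~Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem[LW]{LW} M.-C.~Lee and J.~Wan, \emph{Rigidity of contracting map using harmonic map heat flow}, arXiv:2306.12258.

\bibitem[Lis]{Lis} M.~Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.

\bibitem[Lla]{Lla} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998), 55--71.

\bibitem[MWXYZ]{MWXYZ} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{Positive scalar curvature and higher $\hat A$-genera}, arXiv:2612.11678.

\bibitem[M\"ul]{Mul} R.~M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.

\bibitem[O1]{O1} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn width}, preprint (2026), github.com/openai/math.

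\bibitem[O3]{O3} OpenAI, \emph{Spectral scalar curvature and Urysohn width in dimension three}, preprint (2026), github.com/openai/math.

\bibitem[Per]{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[RT]{RT} O.~Riedler and T.~Tony, \emph{Scalar-rigid submersions are Riemannian products}, arXiv:2601.14117.

\bibitem[SY]{SY} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem.~II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem[SS]{SS} C.~Sun and Y.~Sun, \emph{Scalar curvature rigidity of bi-invariant metrics on compact semisimple Lie groups}, arXiv:2612.26422.

\bibitem[Ton]{Ton} T.~Tony, \emph{Scalar curvature rigidity and the higher mapping degree}, J. Funct. Anal. 288 (2025).

\bibitem[WWXZ]{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

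\end{thebibliography}
\end{document}
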